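# Bounded electromagnetic potentials are determined by one boundary patch, without decay at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kian proved that full Cauchy data determine the magnetic field and the electric potential in a domain contained in a three-dimensional cylinder, under integrability conditions at infinity. We prove this for every open subset of a slab in $\mathbb R^n$, $n\ge2$, and for all bounded complex potentials, with no decay. We also show that measurements on one arbitrarily small boundary patch suffice in any connected open set, bounded or not, on which the Dirichlet problem is Fredholm. The potentials need not be known near the boundary.

## 1. Introduction

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open, and let $A\in L^\infty(\Omega;\mathbb C^n)$ and $q\in L^\infty(\Omega;\mathbb C)$. Put
$$L_{A,q}=(\nabla+iA)^2+q,\qquad \mathfrak a_{A,q}(u,v)=\int_\Omega(\nabla+iA)u\cdot(\nabla-iA)v-quv .$$
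Dot products and dual pairings are bilinear, so $L_{A,q}^t=L_{-A,q}$. For a subspace $\mathcal V$ with $H^1_0(\Omega)\subset\mathcal V\subset H^1(\Omega)$, define the Cauchy data
$$\mathcal C_{A,q}(\mathcal V)=\big\{\big(u+H^1_0(\Omega),\ \mathfrak a_{A,q}(u,\cdot)|_{\mathcal V}\big):\ u\in\mathcal V,\ L_{A,q}u=0\big\}.$$
The full data of [12, 16] are $\mathcal D_{A,q}=\mathcal C_{A,q}(H^1(\Omega))$.

For an open set $X\supset\Omega$, the partial data are $\mathcal C^X_{A,q}=\mathcal C_{A,q}(H^1_0(X)|_\Omega)$. They are determined by $\mathcal D_{A,q}$, and they describe inputs and observations on $\partial\Omega\cap X$ only. Measurements on one patch correspond to $X=\Omega\cup B$, where $B$ is a small ball centred on the boundary.

### Previous results

*Unbounded domains.* Kian [12, Theorem 1.1] proved that $\mathcal D_{A_1,q_1}=\mathcal D_{A_2,q_2}$ implies $dA_1=dA_2$ and $q_1=q_2$ under the following assumptions: $\Omega\subset\omega\times\mathbb R$ with $\omega\subset\mathbb R^2$ bounded, the $A_j$ are real, and
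$$A_j\in L^\infty\cap L^2,\qquad A_1-A_2\in L^1,\qquad q_j\in L^\infty,\qquad q_1-q_2\in L^2 .$$
He also indicates an extension to higher-dimensional cylinders, and notes that his construction does not apply to a slab or a half-space. To my knowledge this is still the most general uniqueness theorem for non-compactly supported, non-periodic electromagnetic potentials. Stability is studied in [13], and periodic potentials in [1]. The slab results [15, 17, 18] concern compactly supported potentials.

*Bounded domains.* Krupchyk and Uhlmann [16] treat bounded $A,q$ with full data for $n\ge3$. Haberman [5] allows certain unbounded potentials. The partial data theorems [2, 9, 11, 23] impose geometric conditions on the measurement sets. Arbitrary patches are allowed in dimension two for more regular coefficients [7, 8]. Uhlmann and Wang [24] recover an electric potential near a strictly convex patch in dimension three.

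Two recent preprints of OpenAI [19, 20] solve the one-patch problem at zero frequency on compact manifolds of dimension $n\ge3$. They treat smooth metrics, smooth conductivities and smooth unitary connections.

### New results

Write $L_j=L_{A_j,q_j}$. We call $L_1$ and $L_2$ *gauge equivalent* on an open set if $q_1=q_2$ there and some nowhere vanishing, locally Lipschitz function $g$ satisfies
$$\nabla g=i(A_1-A_2)g .$$
We call $g$ a *gauge*. In this case $L_2g=gL_1$ as operators, and $dA_1=dA_2$.

**Theorem 1.** *Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be any open set lying between two parallel hyperplanes. Let $A_j\in L^\infty(\Omega;\mathbb C^n)$ and $q_j\in L^\infty(\Omega;\mathbb C)$. If $\mathcal D_{A_1,q_1}=\mathcal D_{A_2,q_2}$, then $L_1$ and $L_2$ are gauge equivalent on $\Omega$. In particular $dA_1=dA_2$ and $q_1=q_2$.*

**Theorem 2.** *Let $n\ge2$ and let $\Omega\subset X\subset\mathbb R^n$ be connected open sets with $X\not\subset\overline\Omega$. Let $A_j,q_j$ be bounded and complex valued on $\Omega$. Assume one of the following.*

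*(a) The operators $L_j:H^1_0(\Omega)\to H^{-1}(\Omega)$ are Fredholm.*

*(b) $\Omega\subset\omega\times\mathbb R^m$ and $X=\omega'\times\mathbb R^m$, where $1\le m\le n-1$ and $\omega'\supset\omega$ is a bounded $C^2$ domain in $\mathbb R^{n-m}$. For some unit vector $e$, the outer normal $\mathbf n$ of $\omega'$ satisfies $e\cdot\mathbf n<0$ on $\overline\omega\cap\partial\omega'$.*

*If $\mathcal C^X_{A_1,q_1}=\mathcal C^X_{A_2,q_2}$, then $L_1$ and $L_2$ are gauge equivalent on $\Omega$.*

Theorem 1 is case (b) with $m=n-1$ and $\overline\omega\subset\omega'$, applied to each component of $\Omega$. Theorem 2 has several further consequences.

* Condition (a) always holds if $\Omega$ is bounded. So one arbitrary patch determines bounded measurable electromagnetic potentials up to gauge, in every dimension $n\ge2$. To my knowledge this is new even for $A=0$.
* Condition (a) holds on any $\Omega$, for instance a half-space, if $A_j$ is real and $\operatorname{Re}q_j\le-c<0$.
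* Condition (a) also follows from Assumption 1 of [12]. It therefore removes from [12, Theorem 1.2] both the decay and the knowledge of the potentials near the boundary.
* Condition (b) involves no spectral assumption. It covers measurements on one face of a slab. It also gives [12, Theorem 1.3] without the hypotheses on decay, on $\operatorname{div}A_j$ and on $A_j\cdot\mathbf n$: obtain $\omega'$ by pushing $\partial\omega$ slightly outwards near the illuminated face.

Some hypothesis at infinity is necessary. Outside a ball, $\Delta+1$ and $\Delta+2$ have no nonzero $H^1$ solutions, by Rellich's theorem, so their full data coincide.

Theorem 2 follows from an interior statement. A *Green operator* for $L$ on $\Omega$ is a continuous linear map $G:H^{-1}_{\rm comp}(\Omega)\to H^1_{\rm loc}(\Omega)$ such that $LGf=f$ for all $f$, and $GLv=v$ for all $v\in H^1_{\rm comp}(\Omega)$. No boundary condition is imposed. The transpose $G^t$ is then a Green operator for $L^t$.

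**Theorem 3.** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, be connected and open. Let $L_j$ have locally bounded coefficients and a Green operator $G_j$. Suppose that on a nonempty open set $U\subset\Omega$ the coefficients agree, and that $G_1f=G_2f$ on $U$ for all $f\in L^2_{\rm comp}(U)$. Then $L_1$ and $L_2$ are gauge equivalent on $\Omega$.*

### Method and credit

The outline of the proof of Theorem 3 is that of [19]. One continues a mixed Green kernel towards the diagonal and uses it to transfer solutions of $L_1$ to solutions of $L_2$. One then bounds the transfer on shrinking balls by comparing raising and lowering operators on spherical harmonics. That comparison goes back to tensor tomography [4, 21]. No result of [19, 20] is used here.

Those papers work with traces on moving spheres, second-order jets of solutions and derivatives of the coefficients. These are unavailable for bounded measurable potentials. The new ingredients that replace them are:

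* a weighted estimate that accepts divergence-form errors (Section 5);
* a lifting of harmonic polynomials to exact solutions that depends smoothly on the centre of the ball, together with an absorption argument over radii (Section 6, Step 4);
* a Green operator defined by minimizing the Cauchy data, which handles infinity, rough boundaries and the spectrum together (Section 3).

## 2. Preliminaries

We write $\|\cdot\|$ for the $L^2$ norm and $B_r$ for $B(0,r)$. A *solution* of $L$ is an $H^1_{\rm loc}$ function $u$ with $Lu=0$, that is,
$$\Delta u=-\nabla\cdot(iAu)-iA\cdot\nabla u+(A\cdot A-q)u .$$
Bootstrapping the $L^p$ estimates for $\Delta$ shows that solutions lie in $W^{1,p}_{\rm loc}$ for all $p<\infty$. Their interior $W^{1,p}$ and Hölder norms are bounded by their $L^2$ norm. Hence the space $\mathcal S_L(O)$ of square integrable solutions on an open set $O$ is closed in $L^2(O)$, and point evaluations on it are bounded.

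For a smooth cutoff $\chi$, the commutator
$$[L,\chi]u=2\nabla\chi\cdot(\nabla+iA)u+(\Delta\chi)u$$
maps $H^1$ to $L^2$ and $L^2$ to $H^{-1}$.

A *Carleman weight* is a smooth real function $\varphi$ with $\nabla\varphi\ne0$ and
$$\varphi''(\nabla\varphi,\nabla\varphi)+\varphi''(\xi,\xi)>0\quad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi| .$$
For an operator $P$ put $P_\tau=e^{\tau\varphi}Pe^{-\tau\varphi}$. Let $\|v\|_{1,\tau}^2=\|\nabla v\|^2+\tau^2\|v\|^2$, with dual norm $\|\cdot\|_{-1,\tau}$. Hörmander's estimate [6, Chapter VIII] states that
$$\tau^{1/2}\|v\|_{1,\tau}\le C\|\Delta_\tau v\|\tag{2.1}$$
for large $\tau$ and all $v\in H^2$ supported in a fixed compact subset of the domain of $\varphi$. We need its standard $H^{-1}$ version; compare [16, 22].

**Lemma 4.** *Let $O$ be bounded and open, let $\varphi$ be a Carleman weight near $\overline O$, and let $L$ have bounded coefficients. For large $\tau$ the following hold, with constants independent of $\tau$.*

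*(i) If $u$ is a solution on $O$ and $\chi\in C_c^\infty(O)$, then $\|e^{\tau\varphi}\chi u\|\le C_\chi\|e^{\tau\varphi}u\|_{L^2(\operatorname{supp}\nabla\chi)}$.*

*(ii) For $f\in L^2(O)$ there is $v\in H^1(O)$ with $Lv=f$ and $\|e^{-\tau\varphi}(|v|+|\nabla v|)\|\le C\|e^{-\tau\varphi}f\|$.*

*Proof.* Let $v\in H^1_0(O)$. Take a cutoff $\chi_0$ equal to $1$ near $\overline O$ and supported in the domain of $\varphi$. Let $z\in H^1$ solve $(\Delta-\tau^2)z=\Delta_\tau v$. Then
$$\|z\|_{1,\tau}=\|\Delta_\tau v\|_{-1,\tau},\qquad \|\Delta_\tau(v-\chi_0z)\|\le C\tau\|z\|_{1,\tau}.$$
In particular $v-\chi_0z\in H^2$, and (2.1) gives $\|v\|_{1,\tau}\le C\tau^{1/2}\|\Delta_\tau v\|_{-1,\tau}$. Since $\|(L_\tau-\Delta_\tau)v\|_{-1,\tau}\le C\tau^{-1}\|v\|_{1,\tau}$, we obtain
$$\|v\|_{1,\tau}\le C\tau^{1/2}\|L_\tau v\|_{-1,\tau}.\tag{2.2}$$
Taking $v=e^{\tau\varphi}\chi u$ gives (i). Estimate (2.2) for $L^t$ and the Hahn–Banach theorem give (ii). ∎

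As usual, (i) implies unique continuation from open sets.

A *mixed solution* on an open subset of $\mathbb R^n\times\mathbb R^n$ is a continuous function $K(x,y)$ that is a solution of $L_1^t$ in $x$ and a solution of $L_2$ in $y$.

**Lemma 5.** *Let $f\mapsto U_f$ be a bounded linear map from $L^2(O)$ to $\mathcal S_{L_2}(Y)$. Suppose that $U_f=0$ whenever $\int fv=0$ for all $v\in\mathcal S_{L_1^t}(O)$. Then $U_f(y)=\int K(x,y)f(x)\,dx$ for a mixed solution $K$ on $O\times Y$.*

*Proof.* The functional $f\mapsto U_f(y)$ is represented by some $K(\cdot,y)\in L^2(O)$, with norm locally bounded in $y$. By hypothesis $K(\cdot,y)$ lies in the closed subspace $\mathcal S_{L_1^t}(O)$. Evaluation at $x$ on that subspace is represented by some $f_x$, so $K(x,\cdot)=U_{f_x}$ is a solution. The interior Hölder estimates give continuity. ∎

Apply this on pairs of disjoint balls, with both operators equal to $L_j$. The hypothesis holds for $G_j$ because $G_j^t$ is a Green operator for $L_j^t$. Hence
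$$G_jf(y)=\int K_j(x,y)f(x)\,dx\qquad(f\in L^2_{\rm comp},\ y\notin\operatorname{supp}f),$$
where $K_j$ is continuous off the diagonal, and there solves $L_j^t$ in $x$ and $L_j$ in $y$.

## 3. Theorem 3 implies Theorem 2

Extend the potentials by zero outside $\Omega$.

**Lemma 6.** *Under (a) or (b) there is a ball $B_\rho$ such that, for $P\in\{L_1,L_2,L_1^t,L_2^t\}$,*
$$\|v\|_{H^1}\le C\big(\|Pv\|_{H^{-1}(X)}+\|v\|_{L^2(B_\rho)}\big),\qquad v\in H^1_0(\Omega).$$

*Proof.* Assume (a). If the claim fails, there are unit vectors $v_k\in H^1_0(\Omega)$ such that $Pv_k\to0$ in $H^{-1}(\Omega)$ and $v_k\to0$ in $L^2$ of every ball. Since $P$ is Fredholm, a subsequence converges in $H^1$. This is a contradiction.

Assume (b). Choose coordinates in which $e$ is the first basis vector and $x_1\ge1$ on $X$. Let $\varphi=x_1^2/2$. Then $\Delta_\tau=M-N$, with $M=\Delta+\tau^2x_1^2$ and $N=2\tau x_1\partial_1+\tau$. For $v\in H^2(X)\cap H^1_0(X)$, integration by parts gives
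$$\|\Delta_\tau v\|^2=\|Mv\|^2+\|Nv\|^2+4\tau\|\partial_1v\|^2+4\tau^3\|x_1v\|^2-2\tau\int_{\partial X}x_1\mathbf n_1|\partial_{\mathbf n}v|^2 .$$
Also $\|\nabla v\|^2\le\tau^2\|x_1v\|^2+\|Mv\|\|v\|$.

Choose a cutoff $\chi_0$ in the first $n-m$ variables, equal to $1$ near $\overline\omega$, with $\mathbf n_1<0$ on $\partial X\cap\operatorname{supp}\chi_0$. Then (2.1) holds for all $v\in H^2(X)\cap H^1_0(X)$ supported in $\operatorname{supp}\chi_0$. Repeat the proof of (2.2), now solving for $z$ in $H^1_0(X)$ and using $H^2$ regularity for the Dirichlet problem in the $C^2$ cylinder $X$. This gives (2.2) for $P$ and $v\in H^1_0(\Omega)$, with the dual norm taken in $H^{-1}(X)$. Finally fix $\tau$, and recall that $x_1$ is bounded on $X$. ∎

Since $X$ is connected, it contains a boundary point of the closed set $\overline\Omega$. Let $B\Subset X$ be a ball about that point, so small that $X\not\subset\overline\Omega\cup\overline B$. Then $\Omega'=\Omega\cup B$ is connected and $U=B\setminus\overline\Omega$ is nonempty. We claim that
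$$\|v\|_{H^1}\le C\|Pv\|_{H^{-1}(X)},\qquad v\in H^1_0(\Omega').\tag{3.1}$$

Take $\chi\in C_c^\infty(X)$ equal to $1$ near $\overline B$. Apply Lemma 6 to $(1-\chi)v\in H^1_0(\Omega)$, and Gårding's inequality to $\chi v$. This gives (3.1) with an additional $L^2$ norm of $v$ over a bounded set on the right. By Rellich compactness, that term can be dropped if $P:H^1_0(\Omega')\to H^{-1}(X)$ is injective. It is injective by unique continuation from $X\setminus\overline{\Omega'}$. This proves (3.1).

Let $\pi$ be the orthogonal projection of $H^1_0(X)$ onto $H^1_0(\Omega')^\perp$. For $f\in H^{-1}(X)$, define $G_jf$ as the minimizer of
$$\|L_ju-f\|_{H^{-1}(X)}^2+\|\pi u\|_{H^1}^2\quad\text{over}\quad\{u\in H^1_0(X):L_ju=f\text{ in }\Omega'\}.\tag{3.2}$$
By (3.1) for $L_j^t$ and Hahn–Banach, this closed affine space contains an element of norm at most $C\|f\|_{H^{-1}(X)}$. By (3.1) for $L_j$, the quadratic part of the functional is the square of an equivalent Hilbert norm on $H^1_0(X)$. So the minimizer exists, is unique, and depends linearly and continuously on $f$.

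If $f=L_jv$ with $v\in H^1_0(\Omega')$, the functional vanishes at $v$, so $G_jL_jv=v$. Thus $G_j$ is a Green operator on $\Omega'$.

Now let $f\in L^2_{\rm comp}(U)$. Any competitor $u_1$ in (3.2) for $j=1$ solves $L_1u_1=0$ in $\Omega$. Equality of the data gives $w\in H^1_0(\Omega)$ such that $L_2(u_1+w)=L_1u_1$ in $H^{-1}(X)$. Since $\pi w=0$, the function $u_1+w$ is a competitor for $j=2$ with the same value.

The same holds with the indices exchanged. So the two minima agree, and uniqueness gives $G_2f-G_1f\in H^1_0(\Omega)$. In particular $G_1f=G_2f$ on $U$. Theorem 3, applied on $\Omega'$, proves Theorem 2.

The rest of the paper proves Theorem 3.

## 4. Continuation of mixed solutions

We shall use the following local hypothesis.

**(H)** $U_0\Subset\Omega$ is an open ball and $x_0\in\partial U_0$. The coefficients of $L_1$ and $L_2$ agree on $U_0$, and $G_1f=G_2f$ on $U_0$ for all $f\in L^2_{\rm comp}(U_0)$.

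**Lemma 7.** *Assume (H). Let $a>0$ be small and put $\Sigma=\{a<|x-x_0|<4a\}$. There is $b\in(0,a)$ for which there exist*

* *a mixed solution $K'$ on $\Sigma\times B(x_0,b)$, equal to $K_1$ where $y\in U_0$;*
* *a mixed solution $K''$ on $B(x_0,b)\times\Sigma$, equal to $K_2$ where $x\in U_0$.*

*Proof.* The second assertion is the first one for the pair $(L_2^t,L_1^t)$. We prove the first.

Let $\Sigma'=\{a/2<|x-x_0|<5a\}$, and choose balls $\omega_0\Subset\omega_1\Subset\Sigma\cap U_0$. By [3, Chapter I, Lemma 1.1] there is a smooth function $\psi$ on $\overline{\Sigma'}$ that is positive in $\Sigma'$, zero on $\partial\Sigma'$, and has no critical point outside $\omega_0$. For large $\lambda$, the function $\varphi_1=e^{\lambda\psi}-1$ is a Carleman weight near $\overline{\Sigma'}\setminus\omega_0$. Choose $\gamma>0$ with $\varphi_1\ge2\gamma$ on $\Sigma$. Choose $\chi\in C_c^\infty(\Sigma'\setminus\overline{\omega_0})$ equal to $1$ on $\{\varphi_1\ge\gamma\}\setminus\omega_1$.

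Let $f\in L^2(\Sigma)$ with $\|f\|=1$. Solve $L_1v_\tau=f$ on $\Sigma'\setminus\overline{\omega_0}$ by Lemma 4(ii). Then
$$f=L_1(\chi v_\tau)+f_\tau+h_\tau,\qquad\|f_\tau\|\le Ce^{C_1\tau},\qquad\|h_\tau\|\le Ce^{-\gamma\tau},$$
where $f_\tau$ is supported in $\overline{\omega_1}$ and $h_\tau$ in $\Sigma'\cap\{\varphi_1\le\gamma\}$.

The function $U_\tau=G_2f_\tau$ is a solution of $L_2$ on $Y=B(x_0,a/2)$. On $Y\cap U_0$ it equals $G_1f_\tau=G_1f-G_1h_\tau$. Hence $V_\tau=U_{\tau+1}-U_\tau$ satisfies
$$\|V_\tau\|_{L^2(Y)}\le Ce^{C_1\tau},\qquad\|V_\tau\|_{L^2(Y\cap U_0)}\le Ce^{-\gamma\tau}.$$

Let $z$ be the midpoint between $x_0$ and the centre of $U_0$. The function
$$\varphi_2(y)=\lambda'\big(|y-z|^{-1}-|x_0-z|^{-1}\big),\qquad\lambda'>0,$$
is a Carleman weight near $\overline Y$, and it is negative outside $U_0\cup\{x_0\}$. Take $\chi_1\in C_c^\infty(Y)$ equal to $1$ near $x_0$. Choose $\lambda'$ so that $\varphi_2\le-C_1-\gamma$ on $\operatorname{supp}\nabla\chi_1\setminus U_0$.

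Let $\chi_2$ be the product of $\chi_1$ with a cutoff that equals $1$ where $\varphi_2\le\gamma/4$ and $0$ where $\varphi_2\ge\gamma/2$. Lemma 4(i) gives
$$\|e^{\tau\varphi_2}\chi_2V_\tau\|\le Ce^{-\gamma\tau/2}.$$
So on a small ball $B(x_0,b)$, independent of $f$, the functions $U_\tau$ converge in $L^2$ as $\tau\to\infty$ through the integers. The limit is a solution $U_f$ with $\|U_f\|\le C$, and $U_f=G_1f$ on $B(x_0,b)\cap U_0$.

By unique continuation, $U_f$ is linear in $f$ and vanishes whenever $f$ annihilates $\mathcal S_{L_1^t}(\Sigma)$. Lemma 5 gives $K'$. ∎

The next two lemmas do not use (H).

**Lemma 8.** *Let $\rho$ be smooth near $(x_1,y_1)$. Let $\varphi_1,\varphi_2$ be Carleman weights that vanish at $x_1$ and $y_1$ respectively. Suppose that $\rho(x,y)-\varphi_1(x)-\varphi_2(y)$ vanishes at $(x_1,y_1)$ together with its gradient, and that its Hessian there is positive definite on $\ker d\rho$. Then every mixed solution $K$ defined on $\{\rho>0\}$ near $(x_1,y_1)$ extends as a mixed solution to a neighbourhood of that point.*

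*Proof.* Translate the two variables separately so that $x_1=y_1=0$. For small $a,c>0$, the hypothesis gives
$$\varphi_1(x)+\varphi_2(y)>-8c(|x|^2+|y|^2)\ \Longrightarrow\ \rho(x,y)>0\qquad\text{on }B_{3a}\times B_{3a}.$$
Make the following choices in order:

* $b\le a$ such that $|\varphi_2|<ca^2$ on $\overline{B_{2b}}$, and put $\gamma=cb^2$;
* a ball $Y\subset B_b$ about $0$ on which $|\varphi_2|<\gamma$;
* a point $y_*\in Y$ that is a small positive multiple of $\nabla\varphi_2(0)$, and $\gamma'>0$ with $4\gamma'<\varphi_2(y_*)$;
* a ball $O\subset B_a$ about $0$ on which $|\varphi_1|<\gamma'$.

Let $f\in L^2(O)$ with $\|f\|=1$. Lemma 4(ii) gives $v_\tau$ with $L_1v_\tau=f$ on $B_{2a}$ and
$$\|v_\tau\|_{H^1(\{\varphi_1<s\})}\le Ce^{\tau(s+\gamma')}\quad\text{for all }s.$$
Take $\chi\in C_c^\infty(B_{2a})$ equal to $1$ on $B_a$. Let $\theta_s(x)$ be a fixed smooth function of $\varphi_1(x)-s$ that equals $1$ where $\varphi_1\ge s$ and $0$ where $\varphi_1\le s-\gamma'$. With $s_0=-5ca^2$, put
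$$U_\tau(y)=-\int K(x,y)\,\theta_{s_0}[L_1,\chi]v_\tau\,dx,\qquad y\in B_{2b}.$$
On the support of the integrand we have $|x|\ge a$ and $\varphi_1+\varphi_2\ge-7ca^2$. So $U_\tau$ is well defined and is a solution of $L_2$.

Suppose that $s\ge s_0$ and that $K(\cdot,y)$ is defined near $\overline{B_{2a}}\cap\{\varphi_1\ge s-\gamma'\}$. Then $\int K(\cdot,y)L_1(\theta_s\chi v_\tau)=0$. Expanding this identity gives
$$U_\tau(y)=\int K(x,y)\theta_sf\,dx+O\big(e^{\tau(s+\gamma')}\big).\tag{4.1}$$

For $b\le|y|<2b$ we may take $s=-\varphi_2(y)-4\gamma$, with a uniform constant in the error term. Thus $|U_{\tau+1}-U_\tau|\le Ce^{-\tau(\varphi_2+3\gamma)}$ there. By Lemma 4(i),
$$\|e^{\tau\varphi_2}(U_{\tau+1}-U_\tau)\|_{L^2(B_b)}\le Ce^{-3\gamma\tau}.$$
So $U_\tau$ converges in $L^2(Y)$, along the integers, to a solution $U_f$ with $\|U_f\|\le C$.

For $y$ near $y_*$ we may take $s=-2\gamma'$ in (4.1), which gives $U_f(y)=\int K(x,y)f\,dx$. As before, unique continuation and Lemma 5 give a mixed solution on $O\times Y$ that equals $K$ for $y$ near $y_*$.

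Finally, let $(x,y)$ be close to the origin with $\rho(x,y)>0$. Then $\rho$ increases along the segment from $(x,y)$ to $(x,y_*)$. By unique continuation along this segment, the new solution equals $K$ at $(x,y)$. ∎

**Lemma 9.** *Let $r=e^{-\phi}$ be smooth near $y_1$, and suppose that at $y_1$*
$$|\nabla r|<\tfrac14,\qquad\phi''>5r|\nabla\phi|^3I.\tag{4.2}$$
*If $|x_1-y_1|=r(y_1)$, then the conclusion of Lemma 8 holds for $\rho=|x-y|-r(y)$.*

*Proof.* Put $\zeta=\nabla r(y_1)$ and $\theta=(x_1-y_1)/r(y_1)$. Then $\nabla_x\rho=\theta$ and $\nabla_y\rho=-\theta-\zeta$. A vector $(v+w,v)$ lies in $\ker d\rho$ exactly when $\theta\cdot w=\zeta\cdot v$. On such a vector,
$$r\rho''=|w|^2-2(\zeta\cdot v)^2+r^2\phi''(v,v).$$

Define $H_\xi(v)=(\zeta\cdot\xi)|v|^2-2(\zeta\cdot v)(\xi\cdot v)$. If $\xi'\perp\xi$ and $|\xi'|=|\xi|$, then $H_\xi(\xi)+H_\xi(\xi')=0$. So for every $c>0$, a quadratic polynomial with gradient $\xi\neq0$ and Hessian form $r^{-1}H_\xi+c|\cdot|^2$ at a point is a Carleman weight near that point. It therefore suffices to prove that
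$$\mathcal Q=r\rho''-H_\theta(v+w)-H_{-\theta-\zeta}(v)$$
is positive definite on $\ker d\rho$.

Let $\Gamma=(\zeta\cdot v)\theta+(\zeta\cdot\theta)v-(\theta\cdot v)\zeta$. Expanding and using $\theta\cdot w=\zeta\cdot v$, we find
$$\mathcal Q=|w|^2-2w\cdot\Gamma+|\zeta|^2|v|^2+r^2\phi''(v,v)-(\zeta\cdot\theta)|w|^2+2(\zeta\cdot w)(\zeta\cdot v).$$
The number $|\zeta|^2|v|^2-|\Gamma|^2$ is the Gram determinant of $\theta,\zeta,v$, so it is nonnegative. The last two terms of $\mathcal Q$ are therefore bounded in absolute value by
$$2|\zeta||w|^2+|\zeta|^3|v|^2\le4|\zeta||w-\Gamma|^2+5|\zeta|^3|v|^2 .$$
Hence
$$\mathcal Q\ge(1-4|\zeta|)|w-\Gamma|^2+r^2\phi''(v,v)-5|\zeta|^3|v|^2,$$
which is positive definite by (4.2). ∎

## 5. A weighted estimate for sequences of spherical harmonics

Let $\mathcal H_k$ be the space of homogeneous harmonic polynomials of degree $k$, with the Hermitian product $(\cdot,\cdot)$ and the norm $|\cdot|$ of $L^2(S^{n-1})$. Put $\nu_k=k+\frac n2-1$ and $\langle k\rangle=k+1$.

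On the sphere, multiplication by the coordinate $z_j$ equals $S_j+S_j^*$, where $S_j$ raises the degree by one. For $p\in\mathcal H_k$ with $k\ge1$,
$$S_jp=z_jp-\frac{|z|^2}{2\nu_k}\partial_jp,\qquad S_j^*p=\frac{\partial_jp}{2\nu_k}.$$
The identity $\sum z_j^2=1$ and Euler's identity give
$$\sum_jS_j^2=0,\qquad\sum_j|S_j^*p|^2=\frac k{2\nu_k}|p|^2\le\tfrac12|p|^2\le\sum_j|S_jp|^2\le|p|^2.\tag{5.1}$$

Write $\nu=\nu_k$. Differentiating the formula for $S_jp$ gives, on $\mathcal H_k$,
$$(2\nu+2)S_i^*S_j=\delta_{ij}+2\nu S_jS_i^*-2S_iS_j^* .$$
Adding $\nu$ times the same identity with $i$ and $j$ exchanged yields
$$S_i^*S_j+\nu S_j^*S_i=\tfrac12\delta_{ij}+(\nu-1)S_iS_j^*.$$
For $v\in\mathcal H_k^n$ put $S\cdot v=\sum S_jv_j$, $S^*\cdot v=\sum S_j^*v_j$ and $\mathcal R(v)=\frac12|v|^2-|S\cdot v|^2$. The last identity says that
$$\sum_{i,j}(S_iv_j,S_jv_i)=\Big(1-\frac1\nu\Big)|S^*\cdot v|^2+\frac{\mathcal R(v)}\nu .$$

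By (5.1), the maps $p\mapsto(S_j^*p)_j$ on $\mathcal H_{k+1}$ and $p\mapsto(S_jp)_j$ on $\mathcal H_{k-1}$ have orthogonal ranges. Their squared norms are at most $\frac12$ and $1$ respectively. Hence $\mathcal R(v)\ge\frac12|S^*\cdot v|^2\ge0$, and for $k\ge1$
$$\sum_{i,j}(S_iv_j,S_jv_i)\ge\Big(1-\frac3{4\nu}\Big)|S^*\cdot v|^2+\frac{\mathcal R(v)}{2\nu}.\tag{5.2}$$

Call a smooth function $r=e^{-\phi}$ on $\overline{B_3}$ *$\delta$-admissible* if, for some continuous function $\Lambda\ge1$,
$$\phi''\ge I,\qquad|\nabla^j\phi|\le\Lambda^j\quad(j=1,2,3),\qquad r\Lambda^3\le\delta .$$
For a sequence $t=(t_k)_{k\ge0}$ of functions of $y$ with values in $\mathcal H_k$ or $\mathcal H_k^n$, put
$$|t|_+^2=\sum_k\langle k\rangle^3r^{-2k}|t_k|^2,\qquad|t|_-^2=\sum_k\langle k\rangle r^{2-2k}|t_k|^2,\qquad\|t\|_\pm^2=\int|t|_\pm^2\,dy .$$
Set $t_{-1}=0$. For $r\le1$ we have
$$|t|_-+\big|(\nu_kS_jt_{k-1})_k\big|_-\le C|t|_+ .\tag{5.3}$$

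**Proposition 10.** *There are constants $\delta_0\in(0,1/24)$ and $C$, depending only on $n$, with the following property. Let $r$ be $\delta_0$-admissible. Let $t_k\in H^1$ and $F_k,F_k'\in L^2$ be supported in $\overline{B_{5/2}}$, vanish for large $k$, and satisfy*
$$\Delta t_k+4\nu_kS\cdot\nabla t_{k-1}=F_k+\nabla\cdot F_k'\qquad(k\ge0).\tag{5.4}$$
*Then $\|t\|_++\|\nabla t\|_-\le C(\|F\|_-+\|F'\|_+)$.*

*Proof.* We first treat $F'=0$, allowing any compact support in $B_3$. Then $t_k\in H^2$, so by density we may assume that $t_k$ is smooth.

*Conjugation.* Put
$$\psi_k=k\phi+\tfrac12|y|^2,\qquad D_k=\nabla-\nabla\psi_k,\qquad\tilde D_k=\nabla+\nabla\psi_k .$$
The components satisfy $D_{k,j}^*=-\tilde D_{k,j}$ and $[D_{k,i},\tilde D_{k,j}]=2\partial_i\partial_j\psi_k$. Moreover $\psi_k''\ge\langle k\rangle I$ and $|\nabla^j\psi_k|\le C\langle k\rangle\Lambda^j$ for $j=1,2,3$.

Let $e_0=c_0=1$. For $k\ge1$ let $e_k=(4\nu_k+6)^{-1}$ and $c_k=(1+\frac3{2\nu_k})c_{k-1}$. Then $e_k\asymp\langle k\rangle^{-1}$ and $c_k\asymp\langle k\rangle^{3/2}$. Since $\nu_k\ge k$, an elementary computation gives
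$$\frac{e_k^2}{e_{k-1}^2}\le1-\frac7{8\nu_k}\qquad(k\ge1).\tag{5.5}$$
With $u_k=c_ke^{\psi_k}t_k$ and $f_k=e_kc_kre^{\psi_k}F_k$, equation (5.4) becomes
$$f_k=e_krD_k^2u_k+S\cdot D_{k-1}u_{k-1}.$$
We have $\sum\|f_k\|^2\asymp\|F\|_-^2$ and $\sum\|u_k\|^2\asymp\|t\|_+^2$. We shall prove
$$\sum_k\|f_k\|^2\ge c\sum_k\mathcal E_k,\qquad\mathcal E_k=\int\frac{|\nabla u_k|^2}{\langle k\rangle\Lambda^2}+\langle k\rangle|u_k|^2 .\tag{5.6}$$

*First-order terms.* Integrating by parts twice gives
$$\|S\cdot D_ku_k\|^2=\int\sum_{i,j}\Big[(S_i\tilde D_{k,j}u_k,S_j\tilde D_{k,i}u_k)+2\,\partial_i\partial_j\psi_k\,(S_iu_k,S_ju_k)\Big].$$
Let $k\ge1$. Apply (5.1) and (5.2), and multiply the resulting inequality by $1-\frac1{8\nu_k}$. This yields
$$\|S\cdot D_ku_k\|^2-\Big(1-\frac7{8\nu_k}\Big)\|S^*\cdot\tilde D_ku_k\|^2\ge c\int\frac{|S\cdot D_ku_k|^2+\mathcal R(\tilde D_ku_k)}{\langle k\rangle}+\langle k\rangle|u_k|^2\ge c'\mathcal E_k.\tag{5.7}$$
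The last step uses the pointwise bound
$$|\nabla u_k|^2\le C\big(\mathcal R(\tilde D_ku_k)+|S\cdot D_ku_k|^2+\langle k\rangle^2\Lambda^2|u_k|^2\big),$$
which follows from the definition of $\mathcal R$. For $k=0$ we have directly
$$n\|S\cdot D_0u_0\|^2=\|D_0u_0\|^2\ge\|\nabla u_0\|^2+n\|u_0\|^2\ge\mathcal E_0 .$$

*Second-order terms.* Write $D_k^2=M-N$ and $\tilde D_k^2=M+N$, where $M=\Delta+|\nabla\psi_k|^2$ and $N=2\nabla\psi_k\cdot\nabla+\Delta\psi_k$. Then
$$\|r\tilde D_k^2u_k\|^2-\|rD_k^2u_k\|^2=4\operatorname{Re}\int(r^2Mu_k,Nu_k).$$
Integrate by parts, using Rellich's identity with the vector field $r^2\nabla\psi_k$ for the leading term. The right side is then bounded in absolute value by
$$C\int r^2\langle k\rangle\Lambda^2\big(|\nabla u_k|^2+\langle k\rangle^2\Lambda^2|u_k|^2\big).$$
Hence
$$e_k^2\|rD_k^2u_k\|^2\ge e_k^2\|r\tilde D_k^2u_k\|^2-C\delta_0\mathcal E_k.\tag{5.8}$$

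*Cross terms.* Let $k\ge1$. As operators, $D_{k-1}r=rD_k$ and $\tilde D_{k-1}r=r(\tilde D_k-2\nabla\phi)$. Therefore
$$\int(rD_k^2u_k,S\cdot D_{k-1}u_{k-1})+\int(S^*\cdot\tilde D_ku_k,r\tilde D_{k-1}^2u_{k-1})=\sum_j\int\Big(r\big([D_k^2,\tilde D_{k,j}]+2\partial_j\phi\,D_k^2\big)S_j^*u_k,\ u_{k-1}\Big).$$
Here $[D_k^2,\tilde D_{k,j}]=4\nabla\partial_j\psi_k\cdot D_k+2\partial_j\Delta\psi_k$. After one integration by parts in the term containing $\partial_j\phi$, the right side is bounded by
$$C\int r\Lambda\big(|\nabla u_k|+k\Lambda|u_k|\big)\big(|\nabla u_{k-1}|+k\Lambda|u_{k-1}|\big)\le C\delta_0k(\mathcal E_k+\mathcal E_{k-1}).$$
Consequently
$$2e_k\Big|\int(rD_k^2u_k,S\cdot D_{k-1}u_{k-1})\Big|\le\frac{e_k^2}{e_{k-1}^2}\|S^*\cdot\tilde D_ku_k\|^2+e_{k-1}^2\|r\tilde D_{k-1}^2u_{k-1}\|^2+C\delta_0(\mathcal E_k+\mathcal E_{k-1}).\tag{5.9}$$

Expand $\sum\|f_k\|^2$ and use (5.5), (5.7)–(5.9) and the bound for $k=0$. We obtain $\sum\|f_k\|^2\ge(c-C\delta_0)\sum\mathcal E_k$. For small $\delta_0$ this proves (5.6), and hence $\|t\|_+\le C\|F\|_-$.

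Next test (5.4) against $\langle k\rangle r^{2-2k}\overline{t_k}$ and sum over $k$. This gives $\|\nabla t\|_-^2\le C\|t\|_+(\|\nabla t\|_-+\|F\|_-)$, which completes the case $F'=0$.

*General $F'$.* Let $v_k\in H^1_0(B_3;\mathcal H_k)$ solve $(\Delta-\langle k\rangle^2r^{-2})v_k=\nabla\cdot F_k'$. Test this equation against $r^{-2k}\overline{v_k}$ and use $|\nabla\phi|\le\delta_0/r$. We get
$$\|\nabla v\|_++\big\|(\langle k\rangle r^{-1}v_k)_k\big\|_+\le C\|F'\|_+ .$$
Let $\chi\in C_c^\infty(B_3)$ equal $1$ near $\overline{B_{5/2}}$. By (5.3), the sequence $t-\chi v$ satisfies (5.4) with no divergence term, and with a right side whose $\|\cdot\|_-$ norm is at most $C(\|F\|_-+\|F'\|_+)$. The first case now gives the result. ∎

## 6. The local step

**Proposition 11.** *Assume (H). Then $L_1$ and $L_2$ are gauge equivalent near $x_0$, with a gauge that equals $1$ on an open subset of $U_0$ whose closure contains $x_0$.*

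### Step 1. Radii and normalization

For $0<\varepsilon\le1$, let $\Phi_\varepsilon:[0,\infty)\to[0,\infty)$ be the inverse of the function $\Phi\mapsto1-e^{-\Phi/3}+\varepsilon\Phi$. Put
$$r_\varepsilon(y)=\delta\,e^{-\Phi_\varepsilon(|y|^2)}.$$
We have $\Phi_\varepsilon'=(\varepsilon+\frac13e^{-\Phi_\varepsilon/3})^{-1}$, and therefore
$$\tfrac34\le\Phi_\varepsilon'\le3e^{\Phi_\varepsilon/3},\qquad0\le\Phi_\varepsilon''\le(\Phi_\varepsilon')^2,\qquad|\Phi_\varepsilon'''|\le(\Phi_\varepsilon')^3 .$$
Take $\Lambda$ to be a large dimensional multiple of $\Phi_\varepsilon'(|y|^2)$. We can then fix $\delta=\delta(n)$ so that every $r_\varepsilon$ is $\delta_0/2$-admissible. From the definition,
$$r_1\ge e^{-9}\delta\ \text{ on }B_3,\qquad r_\varepsilon(y)\ge\delta(1-|y|^2)_+^3,\qquad\lim_{\varepsilon\to0}r_\varepsilon(y)=0\ \text{ for }|y|\ge1.\tag{6.1}$$

Let $a,b$ be as in Lemma 7. For small $\eta>0$, let $B(x_\eta,\eta)\subset U_0$ be the ball tangent to $\partial U_0$ at $x_0$. Put
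$$\kappa(x)=x_\eta+\frac{2\eta x}{|x|^2},\qquad\lambda(x)=\frac{2\eta}{|x|^2}.$$
The Kelvin transform $\tilde u=\lambda^{(n-2)/2}\,u\circ\kappa$ satisfies
$$L_{\tilde A,\tilde q}\tilde u=\lambda^{(n+2)/2}(L_{A,q}u)\circ\kappa,\qquad\tilde A=(\kappa')^T(A\circ\kappa),\quad\tilde q=\lambda^2\,q\circ\kappa .$$
It carries Green operators, their kernels and mixed solutions to objects of the same kind. Gauges are simply composed with $\kappa$.

We make this transformation and drop the tildes. The point $x_0$ moves to the sphere $\{|x|=2\}$. Put
$$\alpha=\frac{2\eta}{3a}<\alpha'=\frac\eta a<\beta=\frac{4\eta}b,\qquad E=\{|x|>\alpha\},\qquad E_0=\{\alpha<|x|<\alpha'\}.$$
Let $\mu>0$ be a small constant depending only on $n$, to be fixed in Step 4. For sufficiently small $\eta$ we have the following.

* The operators and their Green operators are defined on $E$. The coefficients agree on $\{|x|>2\}$, and $K_1=K_2$ when $|x|,|y|>2$.
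* $K'$ is a mixed solution on $E_0\times\{|y|>\beta\}$, equal to $K_1$ for $|y|>2$.
* $K''$ is a mixed solution on $\{|x|>\beta\}\times E_0$, equal to $K_2$ for $|x|>2$.
* $5\beta<e^{-9}\delta$, and $|A_j|+|q_j|\le\mu$ on $\{|x|\ge1/8\}$.

### Step 2. Continuation to the diagonal

Let $Y\subset E$ be bounded and open, and let $\rho>0$. Call the pair $(Y,\rho)$ *good* if there is a mixed solution on $\{(x,y)\in E\times Y:|x-y|>\rho\}$ that equals $K_2$ for large $|x|$. Let $R(y)$ be the infimum of $\rho$ over good pairs with $y\in Y$. This function is upper semicontinuous.

For fixed $y$, the set $\{x\in E:|x-y|>\rho\}$ is the complement of two closed balls, so it is connected. By unique continuation, the mixed solutions in the definition fit together into a single mixed solution $K$ on $\{|x-y|>R(y)\}$. The kernels $K_2$, $K''$ and $K_1$ show respectively that
$$R(y)\le|y|+2,\qquad R\le2\beta\ \text{ on }E_0,\qquad R(y)=0\ \text{ and }\ K=K_1\ \text{ for }|y|>2.\tag{6.2}$$

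**Claim.** *Let $r$ be positive, smooth, radial and nonincreasing on $B_3$. Suppose that it satisfies (4.2) and that $r>2\beta$ on $B_{1/2}$. If $R\le r$ on $E\cap B_3$, then $R<r$ there.*

Suppose that $R(y_1)=r(y_1)$. By (6.2), $\alpha'\le|y_1|\le2$. Let $\Sigma_1=\partial B(y_1,r(y_1))$. For each $x_1$ in the compact set $\Sigma_1\cap\{|x|\ge\alpha'\}$, Lemma 9 extends $K$ from $\{|x-y|>r(y)\}$ to a product neighbourhood of $(x_1,y_1)$.

If $\Sigma_1$ meets $B_{\alpha'}$, then $|y_1|>\beta$, because $r>2\beta$ on $B_{1/2}$. In this case we also use $K'$. It agrees with $K$ whenever $x\in E_0$, $\beta<|y|<3$ and $|x-y|>r(y)$. Indeed, moving $y$ radially outwards preserves the last inequality, and both kernels equal $K_1$ once $|y|>2$.

Away from $\Sigma_1$ we use $K$ itself. We thus obtain a ball $Y$ about $y_1$, a number $c>0$, and finitely many mixed solutions on products $O_i\times Y$. The open sets $O_i$ cover
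$$E_c=\{x\in E:|x-y_1|>r(y_1)-c\},$$
and each of these mixed solutions agrees with $K$ where $|x-y|>r(y)$.

Since $|\nabla r|<1/4$, we can decrease $c$ so that every $x\in E_c$ satisfies $|x-y|>r(y)$ for all $y$ in some nonempty open subset of $Y$. By unique continuation in $y$, the pieces then agree on their overlaps in $E_c\times Y$. Hence $R(y_1)<r(y_1)$. This contradiction proves the claim.

Consider a continuous one-parameter family of such functions $r$. The condition $R<r$ is open in the parameter, by (6.2) and upper semicontinuity on the compact set $\{\alpha'\le|y|\le2\}$. It is closed by the claim.

Apply this first to $\sigma e^{-|y|^2/200}$, with $\sigma$ decreasing from $6$ to $3\beta$. These functions satisfy (4.2), and we obtain $R<3\beta<r_1$. Then apply it to $r_\varepsilon$, which satisfies (4.2) by admissibility. We conclude that
$$R<\min(3\beta,r_\varepsilon)\quad\text{on }E\cap B_3,\qquad0<\varepsilon\le1 .\tag{6.3}$$
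In particular $R(y)=0$ for $|y|\ge1$.

### Step 3. The transfer

Let $\mathcal A=\{1/4\le|y|\le5/2\}$. Suppose that $y\in\mathcal A$ and that $u$ is a solution of $L_1$ on a ball $B(y,\rho)\subset E$ with $\rho>R(y)$. Define
$$T_yu=\int K(x,y)[L_1,\chi]u\,dx,\tag{6.4}$$
where $\chi\in C_c^\infty(B(y,\rho))$ equals $1$ near $\{x:|x-y|\le R(y)\}$.

Since $K$ solves $L_1^t$ in $x$, the value does not depend on $\chi$. The same $\chi$ works for nearby centres, so $y\mapsto T_yu$ is a solution of $L_2$. For $|y|>2$ we have $T_yu=G_1L_1(\chi u)(y)=u(y)$.

Given $\varepsilon$ and $y$, put $z=(x-y)/r_\varepsilon(y)$. Let $|u|_s$ and $[u]_s$ denote the $H^1$ norm and the $L^2$ norm of $u$ on $\{|z|<s\}$, both computed in the variable $z$. For $1\le s\le2$ define
$$N_\varepsilon(y,s)=\sup\big\{|T_yu|:\ L_1u=0\text{ on }\{|z|<s\},\ |u|_s\le1\big\},\qquad M_\varepsilon(s)=\|N_\varepsilon(\cdot,s)\|_{L^2(\mathcal A)}.$$
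The last norm may be read as an upper integral, so measurability plays no role.

By (6.3) and compactness, $N_\varepsilon$ is bounded for each fixed $\varepsilon$. Moreover,
$$N_\varepsilon(y,s)\le C_*\qquad\text{if }|y|\le\tfrac12\text{ or }|y|\ge\tfrac94,\tag{6.5}$$
with $C_*$ independent of $\varepsilon$. In the first region, $R<3\beta$ and $5\beta<r_\varepsilon\le\delta$, so a cutoff of fixed size can be used in (6.4). In the second region, $T_yu=u(y)$.

### Step 4. A uniform bound for the transfer

We prove that, for a suitable $\mu=\mu(n)$,
$$\sup_{0<\varepsilon\le1}M_\varepsilon(2)<\infty.\tag{6.6}$$
In this step the constants $C$ depend only on $n$. Fix $\varepsilon$, and write $N=N_\varepsilon$ and $M=M_\varepsilon$. Let $0<d\le1/5$ and put $s_j=1+jd$.

**Lifting harmonic polynomials.** Let $\chi_y(x)$ be a fixed smooth function of $(|z|-1)/d$ with values in $[0,1]$, equal to $1$ for $|z|\le s_2$ and to $0$ for $|z|\ge s_3$. Define two forms, with integration over $\mathbb R^n$ in the variable $x$:
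$$\mathfrak b_y(u,v)=\int\nabla u\cdot\nabla v+\frac{1-\chi_y}{d^2r_\varepsilon(y)^2}\,uv,$$
$$\mathfrak e_y(u,v)=\int\chi_y\big[iA_1\cdot(u\nabla v-v\nabla u)+(A_1\cdot A_1-q_1)uv\big].$$
As bounded forms on $H^1(\mathbb R^n)$, they depend smoothly on $y$. Derivatives in $y$ are taken at fixed $x$, so they never fall on $A_1$ or $q_1$.

Put $\|v\|_*^2=\mathfrak b_y(v,\bar v)$ and $\varpi=r_\varepsilon(y)\max(d,s_4-|z|)$. Then
$$\|v/\varpi\|\le C\|v\|_* .$$
On $\{|z|\ge s_3\}$ this follows from the definition of $\mathfrak b_y$. On $\{|z|<s_3\}$ it follows from Hardy's inequality on the ball $\{|z|<s_4\}$, after cutting $v$ off between the radii $s_3$ and $s_4$.

Each $y$-derivative of the coefficients costs a factor $C/(dr_\varepsilon)$. So for $j=0,1,2$,
$$|\nabla_y^j\mathfrak b_y(u,v)|\le C(dr_\varepsilon)^{-j}\|u\|_*\|v\|_*,$$
$$|\nabla_y^j\mathfrak e_y(u,v)|\le C\mu(dr_\varepsilon)^{-j}\,\big\||u|+\varpi|\nabla u|\big\|_{L^2(|z|<s_3)}\,\|v\|_* .$$
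The norm of $u$ in the last line is at most $C\|u\|_*$. If $u$ is harmonic, it is also at most $C\|u\|_{L^2(|z|<s_4)}=Cr_\varepsilon^{n/2}[u]_{s_4}$, by Caccioppoli's inequality.

Let $p$ be a harmonic polynomial in $x$. For small $\mu$, the Lax–Milgram lemma gives a unique $w_y\in H^1(\mathbb R^n)$ such that
$$\mathfrak b_y(w_y,v)+\mathfrak e_y(p+w_y,v)=0\qquad\text{for all }v\in H^1(\mathbb R^n).$$
It depends smoothly on $y$. Differentiating the equation gives $\|\nabla_y^jw_y\|_*\le C\mu(dr_\varepsilon)^{-j}r_\varepsilon^{n/2}[p]_{s_4}$. After rescaling,
$$|\nabla_y^jw_y|_{s_1}\le C\mu\,r_\varepsilon(dr_\varepsilon)^{-j}[p]_{s_4},\qquad j=0,1,2.\tag{6.7}$$
The function $W_yp=p+w_y$ is a solution of $L_1$ on $\{|z|<s_2\}$, and so are its $y$-derivatives.

**The equation for the moments.** Define linear functionals on harmonic polynomials by
$$t(y)p=T_y(W_yp),\qquad P(y)p=T_y(\nabla_yW_yp),\qquad Q(y)p=T_y(\Delta_yW_yp).$$
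In (6.4), the kernel is locally $H^1$ in $y$ with values in $L^2_x$, and it solves $L_2$ in $y$. The factor $[L_1,\chi]W_yp$ is smooth in $y$ with values in $L^2_x$. So the product rule gives, for each fixed $p$,
$$L_2(tp)=2(\nabla+iA_2)\cdot(Pp)-Qp.\tag{6.8}$$

We identify a functional $\ell(y)$ with its sequence of moments $\ell_k(y)\in\mathcal H_k$, defined by
$$\int_{S^{n-1}}\ell_k(y)\,p=\ell(y)\big(p(\cdot-y)\big),\qquad p\in\mathcal H_k.$$
Since $\partial_jp=2\nu_kS_j^*p$, the moments of $\partial_j\ell$ are $\partial_j\ell_k+2\nu_kS_j\ell_{k-1}$. Since $\sum S_j^2=0$, the moments of $\Delta\ell$ are $\Delta\ell_k+4\nu_kS\cdot\nabla\ell_{k-1}$.

We use the norms $|\cdot|_\pm$ associated with the $\delta_0$-admissible function $r=s_5r_\varepsilon$. Suppose that $|\ell p|\le m[p]_{s_4}$ for all $p$. By orthogonality,
$$\sum_k\langle k\rangle(s_4r_\varepsilon)^{-2k}|\ell_k|^2\le Cm^2 .$$
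Hence $|\ell|_-\le Cr_\varepsilon m$ and $|\ell|_+\le Cm/d$, and both series converge geometrically. Together with (6.7), this gives
$$|t|_+\le Cd^{-2}N(y,s_1),\qquad|P|_++|Q|_-\le C\mu d^{-2}N(y,s_1).\tag{6.9}$$

Fix a cutoff $\vartheta$ supported in the interior of $\mathcal A$ and equal to $1$ on $\{1/2\le|y|\le9/4\}$. By (6.8) and (5.3), the sequence $(\vartheta t_k)$ satisfies (5.4) with
$$|F|_-+|F'|_+\le C\mu\big(|\vartheta t|_++|(\nabla(\vartheta t_k))_k|_-\big)+C\big(|P|_++|Q|_-\big)+C\,\mathbf 1_{\operatorname{supp}\nabla\vartheta}\,|t|_+ .$$
The $k$-th equation involves only the indices $k$ and $k-1$. So this bound remains true when all sums are restricted to $k\le k_1$.

Apply Proposition 10 to the sequence truncated at $k_1$. The truncation creates one additional term, $F'_{k_1+1}=4\nu_{k_1+1}(S_j\vartheta t_{k_1})_j$. Its norm tends to zero as $k_1\to\infty$, by the geometric convergence. For small $\mu$, the first term on the right above is absorbed. Letting $k_1\to\infty$ and using (6.5) and (6.9), we get
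$$\|\vartheta t\|_+\le Cd^{-2}\big(\mu M(s_1)+C_*\big).\tag{6.10}$$

**Recovering the transfer from the moments.** Let $J\ge5$ be an integer. Let $u$ be a solution of $L_1$ with $|u|_{s_5}\le1$.

The harmonic function with the same boundary values differs from $u$ by at most $C\mu$ in this norm. Truncating its expansion, we obtain a harmonic polynomial $p=\sum p_k(\cdot-y)$, with $p_k\in\mathcal H_k$, such that
$$|u-p|_{s_5}\le C\mu,\qquad\sum_k\langle k\rangle r^{2k}|p_k|^2\le C .$$
Write $p=p^{\rm lo}+p^{\rm hi}$, where $p^{\rm lo}$ contains the terms with $\langle k\rangle\le1/(Jd)$. By the Cauchy–Schwarz inequality,
$$|T_y(W_yp^{\rm hi})|=|t(y)p^{\rm hi}|\le C(Jd)^2|t(y)|_+ .$$

If $Jd>1$, then $p^{\rm lo}=0$, and we put $u^{\rm lo}=0$. If $Jd\le1$, then $s_J\le2$, and $(s_J/s_5)^k\le e^{kJd}\le e$ for every degree $k$ occurring in $p^{\rm lo}$. Thus $|p^{\rm lo}|_{s_J}\le C$. In this case let $u^{\rm lo}$ be the solution of $L_1$ on $\{|z|<s_J\}$ with the boundary values of $p^{\rm lo}$. It satisfies $|u^{\rm lo}-p^{\rm lo}|_{s_J}\le C\mu$.

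In both cases, $u-u^{\rm lo}-W_yp^{\rm hi}$ is a solution on $\{|z|<s_1\}$. By (6.7), its norm $|\cdot|_{s_1}$ is at most $C\mu$. Applying $T_y$ to the three pieces gives
$$N(y,s_5)\le C\,\mathbf 1_{Jd\le1}\,N(y,s_J)+C\mu N(y,s_1)+C(Jd)^2|t(y)|_+ ,$$
with $C$ independent of $J$. Take $L^2$ norms, using (6.10) where $\vartheta=1$ and (6.5) elsewhere. We obtain
$$M(1+5d)\le C\,\mathbf 1_{Jd\le1}\,M(1+Jd)+CJ^2\big(\mu M(1+d)+C_*\big).$$

**Absorption.** The quantity $Z=\sup_{0<s\le1}sM(1+s)$ is finite by Step 3. Multiply the last inequality by $5d$ and take the supremum over $0<d\le1/5$. This gives
$$Z\le C\big(J^{-1}+J^2\mu\big)Z+CJ^2C_* .$$
Choose first $J$ and then $\mu$, both depending only on $n$, so that $C(J^{-1}+J^2\mu)\le1/2$. Then $M(2)\le Z\le2CJ^2C_*$. This proves (6.6).

### Step 5. The transfer is a gauge

Let $O=\{1<|y|<5/2\}$. This set is connected, and $R=0$ on it. So $T$ maps every solution of $L_1$ on an open subset of $O$ to a solution of $L_2$ on the same set.

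Take a sequence $\varepsilon_l\to0$. By (6.6) and Fatou's lemma, $\liminf_lN_{\varepsilon_l}(y,2)<\infty$ for almost every $y\in O$. Fix such a point $y$, and let $v$ be a solution near $y$ with $v(y)=0$. Since $r_\varepsilon(y)\to0$, continuity and Caccioppoli's inequality give $|v|_2\to0$ as $\varepsilon\to0$. Hence $T_yv=0$.

It follows that $v\,Tu=u\,Tv$ for any two local solutions $u,v$. This holds first almost everywhere, and then everywhere by continuity.

On a small ball $B(y,\rho)$, put $z=(x-y)/\rho$. Let $u_0,u_1,\dots,u_n$ be the solutions of $L_1$ with boundary values $1,z_1,\dots,z_n$. In the variable $z$ the coefficients are $O(\rho)$. So, as $\rho\to0$,
$$u_0\to1,\qquad u_j\to z_j\qquad\text{in }H^1(|z|<1)\text{ and locally uniformly.}\tag{6.11}$$
In particular, nonvanishing local solutions exist. The quotients $g=Tu_0/u_0$ therefore define a single function on $O$, which lies in $W^{1,p}_{\rm loc}$ for all $p<\infty$. It satisfies $Tu=gu$ for every local solution $u$, and $g=1$ where $|y|>2$.

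Put $V=\nabla g-i(A_1-A_2)g$. The equations $L_1u=0$ and $L_2(gu)=0$ give
$$\nabla\cdot(Vu)+V\cdot\nabla u+\big[i(A_1+A_2)\cdot V+(q_2-q_1)g\big]u=0.\tag{6.12}$$
Multiply by a second solution $v$, and subtract the same identity with $u$ and $v$ exchanged. The result is
$$V\cdot(v\nabla u-u\nabla v)=0\quad\text{almost everywhere.}$$
At an $L^2$ Lebesgue point $y$ of $V$, take $v=u_0$ and $u=u_j$, and let $\rho\to0$. By (6.11), $V_j(y)=0$.

Thus $\nabla g=i(A_1-A_2)g$ on $O$. So $g$ is locally Lipschitz and $|\nabla g|\le C|g|$. By Gronwall's inequality its zero set is open and closed in $O$, and it is therefore empty. Now (6.12) gives $q_1=q_2$ on $O$. Undoing the Kelvin transform proves Proposition 11. ∎

## 7. Proof of Theorem 3

Fix a ball $U_*\Subset U$. Call an open set $O\subset\Omega$ *matched* if $L_1$ and $L_2$ are gauge equivalent on $O$, with a gauge $g$ such that
$$G_2f=g\,G_1f\ \text{ on }O\qquad\text{for all }f\in L^2(U_*).$$
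The set $U$ is matched, with $g=1$.

Such a gauge is unique. To see this, let $B\Subset U_*$ be a small ball. Choose $f\in L^2(B)$ such that $\int fv\ne0$ for some solution $v$ of $L_1^t$ near $\overline B$. Then $G_1f$ is not supported in $\overline B$. By unique continuation, it vanishes on no open subset of the connected set $\Omega\setminus\overline B$. Using two such balls with disjoint closures, we see that $g$ is determined on a dense set, and hence everywhere.

Consequently the union of all matched sets is matched. Let $\mathcal U$ be its component containing $\overline{U_*}$, and let $g$ be the gauge there.

For $\psi\in C_c^\infty(\mathcal U)$, the function $gG_2^t(\psi/g)-G_1^t\psi$ is a solution of $L_1^t$ on $\mathcal U$. It vanishes on $U_*$, by the matching identity and the fact that $g=1$ there. So it vanishes on $\mathcal U$. Transposing, we get
$$G_2(gf)=g\,G_1f\ \text{ on }\mathcal U\qquad\text{for all }f\in L^2_{\rm comp}(\mathcal U).\tag{7.1}$$

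Suppose that $\mathcal U\ne\Omega$. Then there are a ball $U_0\subset\mathcal U$ with $\overline{U_0}\subset\Omega$ and a point $x_0\in\partial U_0\setminus\mathcal U$. On $U_0$ write $g=e^{i\gamma}$. The gradient $\nabla\gamma=A_1-A_2$ is bounded on $U_0$, so $\gamma$ extends to a Lipschitz function on $\mathbb R^n$.

The operator $e^{-i\gamma}L_2e^{i\gamma}=L_{A_2+\nabla\gamma,q_2}$ has the Green operator $e^{-i\gamma}G_2e^{i\gamma}$. By (7.1), this pair and $(L_1,G_1)$ satisfy (H). Apply Proposition 11 and multiply the resulting gauge by $e^{i\gamma}$. We obtain a gauge $\tilde g$ for $L_1,L_2$ on a ball $O$ about $x_0$, which we may take disjoint from $U_*$. It equals $g$ on a nonempty open subset of $O\cap U_0$.

For $f\in L^2(U_*)$, the function $G_2f-\tilde g\,G_1f$ is a solution of $L_2$ on $O$ that vanishes on this open subset. So it vanishes on $O$. Thus $O$ is matched and $x_0\in\mathcal U$, a contradiction.

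Hence $\mathcal U=\Omega$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
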